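\documentclass[reqno, 10pt]{amsart}
\usepackage{amssymb}
\usepackage[top=3.5cm, bottom=2.7cm, left=3cm, right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Edge universality with dependent coordinates]{A Necessary and Sufficient condition for Edge Universality of Gram matrices with dependent coordinates}
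\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Edge universality, Tracy--Widom distribution, sample covariance matrix, log-concave measure}

\begin{abstract}
We prove the Tracy--Widom law for Gram matrices, or equivalently sample covariance matrices, of independent isotropic vectors $x_1,\dots,x_N\in\R^n$ whose coordinates need not be independent. The standing assumption involves only four moments: $\Var(x_a^TAx_a)\le N^{o(1)}\|A\|_{\HS}^2$ for all symmetric $A$. We show that the extreme eigenvalues are universal whenever the entries of $H=(X^TX-nI)/\sqrt{nN}$ tend to zero uniformly in probability. This is the condition found by Lee and Yin for Wigner matrices. For identically distributed vectors it is necessary and sufficient for the Tracy--Widom law to hold at both edges for all aspect ratios $N/n\in(0,1)$. In particular, the Tracy--Widom law holds for every isotropic log-concave distribution, and for sign matrices generated from $O(N\log N)$ random bits.
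\end{abstract}

\maketitle

\section{Background and Main result}

Edge universality is the assertion that the extreme eigenvalues of a large random matrix fluctuate like those of the Gaussian ensembles, for which the limit was identified by Tracy and Widom \cite{TW}. For Wigner matrices $h_{ij}=N^{-1/2}x_{ij}$ it was proved under successively weaker hypotheses in \cite{So,TV,EYY}, among other works. Lee and Yin \cite{LY} then showed that it holds if and only if
\be\label{LYcrit}
\lim_{s\to\infty}s^4\,\p(|x_{12}|\ge s)=0 .
\ee
Condition \eqref{LYcrit} says exactly that the largest off-diagonal entry of the matrix tends to zero in probability. The theory of sample covariance matrices with independent entries developed in parallel \cite{Jo,Pe,PY1}, and Ding and Yang \cite{DY} obtained the criterion \eqref{LYcrit} in that setting.

These results determine how many moments are needed when all entries are independent. They leave open whether the independence is needed. For sample covariance matrices this is a basic question, since different observations are often independent while the coordinates of one observation rarely are.

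On the macroscopic scale the answer is known. The Marchenko--Pastur law requires only that quadratic forms in one observation concentrate \cite{MP,BZ,PP,Ya}. Under a tail condition on projections, Chafa\"i and Tikhomirov \cite{CT} proved that the extreme eigenvalues converge to the edges of its support.

Less is known on the scale of the fluctuations. The Tracy--Widom law was proved for vectors with independent coordinates divided by their norm \cite{BPZ,PY2}. Bao and Xu \cite{BX} proved it for log-concave vectors that are unconditional, that is, invariant under sign changes of the coordinates. Fan, Ma, Paquette and Wang \cite{FMPW} proved optimal averaged local laws for vectors whose quadratic forms concentrate with very high probability. For matrices built from linear codes, the empirical spectral distribution was studied in \cite{BT}.

In this paper we show that the criterion of Lee and Yin remains valid without independence of the coordinates. We assume no symmetry, no structure of the cumulants, and no moment beyond the fourth.

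\begin{defn}[Gram ensemble]\label{def:gram}
Fix $C_0>1$ and let $N/C_0\le n\le N^{C_0}$. Let $x_1,\dots,x_N$ be independent random vectors in $\R^n$, whose laws may depend on $N$ and on the index. Assume that
\be\label{var}
\E\, x_ax_a^T=I,\qquad \Var(x_a^TAx_a)\le\Gamma\|A\|_{\HS}^2\quad\text{for every real symmetric }A,
\ee
where $2\le\Gamma\le N^{o(1)}$. The associated Gram ensemble is the $N\times N$ matrix $H$ with entries
\[
h_{ab}=\frac{\langle x_a,x_b\rangle-n\delta_{ab}}{\sqrt{nN}} .
\]
Its eigenvalues are denoted by $\lambda_1\le\dots\le\lambda_N$, and we put $\gamma=\sqrt{N/n}$.
\end{defn}

The numbers $n+\sqrt{nN}\lambda_k$ are, apart from zeros, the eigenvalues of $\sum_ax_ax_a^T$. The normalization is that of a Wigner matrix, since $\E h_{ab}^2=1/N$ for $a\neq b$. When $\gamma\to0$, the matrix $H$ may be regarded as a Wigner matrix with dependent entries.

Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_1$ point process, that is, the limit of the rescaled largest eigenvalues of the GOE. The law of $\mathfrak a_1$ is the Tracy--Widom distribution. Our main results are the following two theorems.

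\begin{thm}\label{thm:main}
Let $H$ be a Gram ensemble such that
\be\label{small}
\max_{a,b}|h_{ab}|\to0\quad\text{in probability.}
\ee
Then, for every fixed $k$,
\[
\frac{N^{2/3}}{(1+\gamma)^{4/3}}\big(\lambda_N-2-\gamma,\dots,\lambda_{N-k+1}-2-\gamma\big)\Longrightarrow(\mathfrak a_1,\dots,\mathfrak a_k).
\]
If moreover $N\le(1-1/C_0)n$, then also
\[
\frac{N^{2/3}}{(1-\gamma)^{4/3}}\big(\gamma-2-\lambda_1,\dots,\gamma-2-\lambda_k\big)\Longrightarrow(\mathfrak a_1,\dots,\mathfrak a_k).
\]
\end{thm}

\begin{thm}\label{thm:crit}
For each $n$, let $x,x',x_1,x_2,\dots$ be i.i.d.\ vectors in $\R^n$ satisfying \eqref{var} with $\Gamma\le n^{o(1)}$. Consider the condition that, for every $\delta>0$,
\be\label{crit}
n\,\p\big(|\|x\|^2-n|\ge\delta n\big)\to0,\qquad
n^2\,\p\big(|\langle x,x'\rangle|\ge\delta n,\ \|x\|^2\le2n,\ \|x'\|^2\le2n\big)\to0 .
\ee
\begin{itemize}
\item Sufficient condition: if \eqref{crit} holds, then for every $y>0$ and $N=\lfloor yn\rfloor$ the largest eigenvalues converge as in Theorem \ref{thm:main}. So do the smallest eigenvalues when $y<1$.
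\item Necessary condition: if \eqref{crit} fails, then for every sufficiently small $y>0$ and $N=\lfloor yn\rfloor$,
\[
\limsup_{n\to\infty}\p(\|H\|\ge4)>0 .
\]
In particular, the Tracy--Widom law fails at one of the two edges.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
Let $N/C_0\le n\le N^{C_0}$. The conclusions of Theorem \ref{thm:main} hold in each of the following cases.
\begin{enumerate}
\item Each $x_a$ is log-concave, with mean zero and identity covariance. An example is the uniform distribution on any convex body in isotropic position.
\item Each $x_a$ takes values in $\{\pm1\}^n$, and any six of its coordinates are independent and uniform.
\end{enumerate}
\end{cor}

\begin{rem}
Let $n=2^r-1$. A uniform word of the dual of the triple-error-correcting BCH code has six-wise independent coordinates and is generated by $3r$ bits \cite{MS}. Thus $O(N\log N)$ random bits produce the Tracy--Widom law.

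A uniform word of the dual of the double-error-correcting BCH code has four-wise independent coordinates. It has the same first four moments as a vector of independent signs, so it satisfies \eqref{var}. However, $\p(x=x')=(n+1)^{-2}$, so \eqref{crit} fails. Hence \eqref{crit} does not follow from \eqref{var}, and matching four moments does not by itself give edge universality.
\end{rem}

\begin{rem}
The necessity in Theorem \ref{thm:crit} is under the standing assumption \eqref{var}, and it concerns all aspect ratios together. We do not claim that \eqref{small} is necessary at one fixed ratio, where a few entries of small fixed size should be harmless. We treat only the identity population covariance, and we do not determine the largest admissible growth of $\Gamma$.
\end{rem}

The proof in \cite{LY} truncates the entries and replaces them one at a time. Neither step is available here, and we use two other observations.

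1. We add the vectors one at a time, and move the spectral parameter so that the Green function $G$ is almost a martingale. Its predictable variation is controlled by \eqref{var}. When $x_c$ is added, the jump of $x_a^TGx_b$ is essentially the product of $x_a^TGx_c$ and $x_c^TGx_b$. Therefore the smallness in \eqref{small} propagates, and we obtain bounds of very high probability from four moments.

2. We identify the limit through the loop equations, using the characterization of the Airy process by Bourgade and Huang \cite{BH}. The law of the vectors enters these equations through its fourth cumulant tensor, contracted with two Green functions. A norm bound shows only that this term is of the same order as the main terms. We prove that it satisfies a stable self-consistent equation, which makes it smaller by a factor $N^{-1/12}$, whatever the tensor is.

The first observation builds on the method of characteristics (see \cite{AH,SW}, and \cite{HK} for a version with jumps) and on the barrier method for sums of rank-one matrices \cite{BSS,SV,CT}. We also use recursive moment estimates in the manner of \cite{LS}. The derivation of tail bounds from loop equations follows \cite{BMP}.

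Sections \ref{sec2} and \ref{sec3} contain the notation and the statements of our tools. The main results are deduced from these tools in Section \ref{sec4}. The first observation is developed in Section \ref{sec5} and the second in Section \ref{sec6}.

\section{Notations}\label{sec2}

We treat both edges at once. For the smallest eigenvalues, we replace $H$ by $-H$ and $\gamma$ by $-\gamma$. From now on $\gamma=\pm\sqrt{N/n}$ is a signed parameter such that $|\gamma|$ and $1/(1+\gamma)>0$ are bounded. We study the largest eigenvalues of the matrix $H$ with entries
\[
h_{ab}=\gamma\langle\xi_a,\xi_b\rangle-\delta_{ab}/\gamma,\qquad\text{where}\quad\xi_a=x_a/\sqrt N .
\]
We put
\[
L=2+\gamma,\qquad \mu_*=(1+\gamma)^{-1},\qquad \sigma=(1+\gamma)^{4/3}.
\]

Throughout, $\e>0$ is a small constant. We write $A\lesssim B$ if $|A|\le CB$, and $A\asymp B$ for the two-sided bound. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le N^{C\e}B$ for large $N$, with $C$ independent of $\e$.

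\begin{defn}[High probability events]
An event holds \emph{with high probability on} $\Omega'$ if, for every $D>0$ and all large $N$, the part of $\Omega'$ where it fails has probability at most $N^{-D}$. We fix a sequence $\delta_N\to0$ with $\delta_N\ge1/\log N$, and define
\[
\Omega=\Big\{\max_{b,c}|h_{bc}|\le\delta_N\Big\},\qquad
\Omega_a=\Big\{\max_{b,c\ne a}|h_{bc}|\le\delta_N\Big\}.
\]
\end{defn}

Under \eqref{small} we choose $\delta_N$ such that $\p(\Omega)\to1$.

\begin{defn}[Green functions]
For $z\notin\R$, let
\[
K=\gamma\sum_a\xi_a\xi_a^T-\gamma^{-1}I,\qquad G(z)=(K-z)^{-1},\qquad m(z)=\gamma^{-1}+N^{-1}\tr G(z).
\]
We write $H_a,K_a,G_a,m_a$ for the same objects with the vector $\xi_a$ omitted, and
\[
Q_a=\gamma^{-1}+\xi_a^TG_a\xi_a,\qquad Z_a=Q_a-m_a,\qquad W_a=\xi_a^TG_a^2\xi_a .
\]
The symbols $\E_a$, $\p_a$ and $\|\cdot\|_a$ denote expectation, probability and the $L^2$ norm with respect to $x_a$ alone.
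\end{defn}

The matrices $K$ and $H$ have the same eigenvalues, except for the multiplicity of $-1/\gamma$. This point is at distance $(1+\gamma)^2/|\gamma|\gtrsim1$ from $L$. We have $\E_aZ_a=0$. By \eqref{var}, every complex matrix $A$ independent of $x_a$ satisfies
\be\label{quad}
\|\xi_a^TA\xi_a-N^{-1}\tr A\|_a\le\sqrt\Gamma\,N^{-1}\|A\|_{\HS}.
\ee

The formulas for a rank-one perturbation give
\be\label{rank1}
G=G_a-\frac{G_a\xi_a\xi_a^TG_a}{Q_a},\qquad m-m_a=-\frac{W_a}{NQ_a},\qquad \det(z-H)=(1+\gamma z)Q_a\det(z-H_a).
\ee
In particular $G\xi_a=G_a\xi_a/(\gamma Q_a)$, so the identity $(K-z)G=I$ becomes
\be\label{ident}
(1+\gamma z)G=\gamma\sum_a\frac{\xi_a(G_a\xi_a)^T}{Q_a}-\gamma I .
\ee
Define
\[
\zeta(\mu)=\frac{\mu}{1-\gamma\mu}+\frac1\mu,\qquad P(\mu)=(1-\gamma\mu)(z-\zeta(\mu))=z(1-\gamma\mu)-\mu+\gamma-\frac1\mu .
\]
The trace of \eqref{ident} is the self-consistent equation
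\be\label{sce}
P(m)=\frac1N\sum_a\Big(\frac1{Q_a}-\frac1m\Big).
\ee

We have $1-\gamma\mu_*=\mu_*$, $\zeta(\mu_*)=L$, $\zeta'(\mu_*)=0$ and $\zeta''(\mu_*)=2\sigma^3$. For $\mu=\mu_*+\alpha+i\beta$ with real $\alpha,\beta$,
\be\label{imzeta}
\im\zeta(\mu)=\beta\big(|1-\gamma\mu|^{-2}-|\mu|^{-2}\big),\qquad |\mu|^2-|1-\gamma\mu|^2=2\alpha+(1-\gamma^2)(\alpha^2+\beta^2).
\ee

\begin{defn}[Reference points]
Let $c_1>0$ be a small constant. We put
\[
\nu=N^{-1/3+\e},\qquad \mu_\tau=\mu_*+\tau+i\nu,\qquad z_\tau=\zeta(\mu_\tau)\qquad(\nu\le\tau\le c_1).
\]
\end{defn}

These points satisfy
\[
\im z_\tau\asymp\nu\tau,\qquad|z_\tau-L|\lesssim\tau^2,\qquad|\partial_\tau z_\tau|\lesssim\tau,\qquad\re z_\tau-L\asymp\tau^2\ \text{ for }\tau\ge2\nu .
\]
We fix a constant $c_2>0$ such that $L+c_2\le\re z_{c_1}$ and $|L+1/\gamma|\ge2c_2$.

For a real vector $v$ and the resolvent $G$ of any real symmetric matrix, we will often use
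\be\label{ward}
\begin{gathered}
\|G(z)v\|^2=\frac{\im v^TG(z)v}{\im z},\qquad \|G(z')v\|\le\Big(1+\frac{|z-z'|}{|\im z'|}\Big)\|G(z)v\|,\\
|v^TG(z')v-v^TG(z)v|\le|z-z'|\,\|G(z)v\|\,\|G(z')v\| .
\end{gathered}
\ee
Summation over an orthonormal basis gives the corresponding relations for traces and Hilbert--Schmidt norms.

Finally, we define the rescaled Stieltjes transform by
\be\label{defs}
s(w)=\sigma N^{1/3}\big(m(L+\sigma N^{-2/3}w)-\mu_*\big)=\text{const}+\sum_j\frac1{a_j-w}.
\ee
Here the constant is real, and the $a_j$ are the eigenvalues of $N^{2/3}(K-L)/\sigma$.

\section{Tools}\label{sec3}

For $w_1,\dots,w_p\notin\R$, let
\[
\mathcal L(w_1,\dots,w_p)=\big(s(w_1)^2+s'(w_1)-w_1\big)\prod_{k=2}^ps(w_k)
+2\sum_{k=2}^p\partial_{w_k}\frac{s(w_1)-s(w_k)}{w_1-w_k}\prod_{l\ne1,k}s(w_l).
\]
At coinciding points the difference quotient is extended holomorphically. The following special case of \cite[Theorem 1.12]{BH} is the only deep input of the proof of Theorem \ref{thm:main}.

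\begin{thm}[Bourgade--Huang]\label{thm:BH}
For each $N$, let $s(w)$ be a random function of the form $\mathrm{const}+\sum_j(a_j-w)^{-1}$, with a real constant and finitely many real $a_j$. Let $\Omega$ be events with $\p(\Omega)\to1$ such that $\one_\Omega s(w)$ has finite moments of all orders. Suppose that, for every $p\ge1$,
\[
\E\,\one_\Omega\mathcal L(w_1,\dots,w_p)\to0
\]
uniformly on compact subsets of $(\mathbb C\setminus\R)^p$. Then $\sum_j\delta_{a_j}$ converges in distribution, for the vague topology, to the Airy$_1$ point process.
\end{thm}

We also use a standard variant of Freedman's inequality \cite{Fr}. Its point is that the bound on the jumps need not hold almost surely.

\begin{lem}\label{lem:mart}
Let $(d_i)$ be complex martingale differences and let $(r_i)$ be nonnegative and adapted. Write $\E^{(i)}$ for the conditional expectation given the past before step $i$. For $c,D>0$ there is $C$ such that, for any deterministic $b>0$, the following two implications hold outside an event of probability $O(N^{-D})$:
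\begin{align*}
\max_i|d_i|\le b\ \text{ and }\ \sum_i\E^{(i)}|d_i|^2\le N^{-c}b^2\quad&\Longrightarrow\quad\Big|\sum_id_i\Big|\le Cb,\\
\max_ir_i\le b\ \text{ and }\ \sum_i\E^{(i)}r_i\le N^{-c}b\quad&\Longrightarrow\quad\sum_ir_i\le Cb .
\end{align*}
\end{lem}

\begin{proof}
We may assume that $b=1$ and that $d_i$ is real. Let $e^\lambda=N^c$. For $y\le1$ we have $e^{\lambda y}\le1+\lambda y+N^cy^2$. Since $\E^{(i)}(d_i\wedge1)\le0$, the process
\[
\exp\Big(\sum_i\big(\lambda(d_i\wedge1)-N^c\,\E^{(i)}d_i^2\big)\Big)
\]
is a supermartingale. Hence the hypothesis and $\sum d_i>C$ occur together with probability at most $eN^{-cC}$. The same applies to $-d_i$. For $r_i$, use $e^{\lambda y}\le1+N^cy$ on $[0,1]$.
\end{proof}

The next three theorems are proved in Sections \ref{sec5} and \ref{sec6}. They hold for every Gram ensemble, uniformly in the laws of the vectors, and for every sufficiently small $\e$. They do not require $\p(\Omega)\to1$.

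\begin{thm}[A priori estimates]\label{thm:apriori}
There is a constant $C$ such that the following hold for every $a$, simultaneously for all $\tau\in[\nu,c_1]$, at $z=z_\tau$.
\begin{enumerate}
\item With high probability on $\Omega_a$, we have $|m_a-\mu_\tau|\le C\nu$.
\item With high probability on $\Omega$, we have $|Q_a-\mu_\tau|\le2\sqrt{\delta_N}$ and $\im Q_a\le C\nu$.
\item Conditionally on $x_a$, and uniformly in its value, with high probability on $\Omega_a$,
\[
\im Q_a\le C\nu\log N\,\Big(1+|h_{aa}|+\max_{b\ne a}h_{ab}^2\Big).
\]
\end{enumerate}
\end{thm}

Let $\Xi_a$ be the part of $\Omega_a$ on which (1) holds. This event does not depend on $x_a$. Let $\Xi$ be the part of $\Omega$ on which (1) and (2) hold for all $a$, so that $\Xi\subset\Xi_a$. By \eqref{ward},
\be\label{normbounds}
\|G_a(z_\tau)\|_{\HS}^2\lesssim N/\tau\quad\text{on }\Xi_a,\qquad\qquad
\|G_a(z_\tau)\xi_a\|^2\lesssim1/\tau\quad\text{on }\Xi .
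\ee

\begin{thm}[Absence of eigenvalues near the edge]\label{thm:gap}
With high probability on $\Omega$, the matrix $H$ has no eigenvalue in $[L+N^{-2/3+21\e},\,L+c_2]$.
\end{thm}

\begin{thm}[Loop equations]\label{thm:loop}
Fix $p\ge1$. Uniformly in $|w_k|\le N^{25\e}$ and $|\im w_k|\ge N^{-\e}$,
\[
\E\,\one_\Omega\mathcal L(w_1,\dots,w_p)\prec N^{-1/12},
\]
where the exponent implicit in $\prec$ may depend on $p$.
\end{thm}

\section{Proof of the main result}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm:crit}: Necessary condition]
Suppose that \eqref{crit} fails for some $\delta$, and let $y<\min(1,\delta^2/16)$. If $|\langle x_a,x_b\rangle-n\delta_{ab}|\ge\delta n$ for some $a,b\le N$, then $\|H\|\ge|h_{ab}|\ge4$. So it suffices to bound the probability of this event from below along a subsequence. When the first limit in \eqref{crit} fails, this follows from the independence of the $\|x_a\|$.

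Suppose that the second limit fails. Let $M$ be the number of pairs $a<b\le N$ satisfying the event that appears in it. Then $\E M\ge c>0$ along a subsequence. By \eqref{var},
\be\label{fourth}
\E_b\langle v,x_b\rangle^4\le(\Gamma+1)\|v\|^4\qquad(v\in\R^n).
\ee
Hence, given $x_a$, the pair $\{a,b\}$ is counted with probability $O(\Gamma n^{-2})$. It follows that $\E M^2\le(1+O(\Gamma/n))\E M+(\E M)^2$. Thus $\p(M>0)\ge(\E M)^2/\E M^2$ is bounded below along the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each fixed $p$ we may take $\e$ as small as we like in Theorem \ref{thm:loop}. Theorem \ref{thm:BH} then shows that $\sum_j\delta_{a_j}$ converges vaguely to the Airy$_1$ process. To obtain the convergence of the $k$ largest points, it remains to prove that
\be\label{tight}
\lim_{t\to\infty}\limsup_{N\to\infty}\p\big(\lambda_N\ge L+t\sigma N^{-2/3}\big)=0 .
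\ee
Theorem \ref{thm:gap} covers an intermediate range. We treat the ranges on its two sides.

\smallskip
\emph{Eigenvalues close to the edge.} Let $w=t+i$ with $1\le t\le N^{24\e}$. Put $s=s(w)$, $F=s^2-w$ and $Y=F\bar F^2$. Then $Y$ is a polynomial in $s(w)$ and $s(\bar w)=\bar s$ with coefficients $O_\prec(1)$. For small $\e$, Theorem \ref{thm:loop} and linearity give
\[
\E\,\one_\Omega\Big[(F+s')Y+2\,\partial_sY\sum_j\frac1{(a_j-w)^3}+2\,\partial_{\bar s}Y\sum_j\frac1{(a_j-w)(a_j-\bar w)^2}\Big]=o(1).
\]
Since $\im w=1$, the two sums and $s'$ are bounded in modulus by $\im s$. Therefore
\[
\E\,\one_\Omega|F|^4\lesssim\E\,\one_\Omega\big[|F|^3\im s+|F|^2|s|\im s\big]+1 .
\]
The distance from $s$ to $\{\pm\sqrt w\}$ is at most $\min(|F|^{1/2},t^{-1/2}|F|)$. This gives
\[
\im s\lesssim1+|F|^{1/2},\qquad\im s\lesssim t^{-1/2}(1+|F|),\qquad|s|\im s\lesssim1+|F| .
\]
We conclude that $\E\one_\Omega|F|^4\lesssim\E\one_\Omega(1+|F|)^{7/2}+1$. Hence $\E\one_\Omega|F|^4\lesssim1$ and $\E\one_\Omega(\im s)^4\lesssim t^{-2}$.

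A point $a_j\in[t-1,t+1]$ forces $\im s\ge1/2$. Summing over integers $t$, the probability that $\Omega$ holds and some $a_j$ lies in $[t_0,N^{23\e}]$ is $O(1/t_0)$.

\smallskip
\emph{Eigenvalues far from the edge.} Let $g_1,\dots,g_N$ be standard Gaussian vectors, independent of everything else. Let $H^{(j)}$ be the Gram ensemble of $x_1,\dots,x_j,g_{j+1},\dots,g_N$. With high probability on $\Omega$, every entry involving a Gaussian vector is at most $\delta_N$ in modulus. By a union bound, with probability $1-o(1)$ the conclusions of Theorems \ref{thm:apriori}(2) and \ref{thm:gap} hold for all $H^{(j)}$ together.

Let $E=L+c_2/2$. By the Gaussian bounds on extreme singular values \cite[Theorem II.13]{DS}, with probability $1-o(1)$ all eigenvalues of $H^{(0)}$ are below $E$. We show by induction that the same is then true for every $H^{(j)}$.

Assume it for $H^{(j)}$. By Theorem \ref{thm:gap}, its eigenvalues are at most $L+o(1)$. Put $a=j+1$, and let $H_a,K_a,Q_a$ refer to $H^{(j+1)}$. Since $H_a$ is also a minor of $H^{(j)}$, its eigenvalues are at most $L+o(1)$. In particular, $E$ is at distance $\gtrsim1$ from the spectrum of $K_a$.

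Choose $\tau\asymp1$ with $\re z_\tau=E$. Then $\|G_a(E)\xi_a\|\lesssim\|G_a(z_\tau)\xi_a\|\lesssim1$, and
\[
Q_a(E)=Q_a(z_\tau)+O(\nu)=\mu_*+\tau+o(1)>0 .
\]
Also $1+\gamma E>0$, because $1+\gamma L>0$ and $-1/\gamma\notin[L,E]$. By \eqref{rank1}, $\det(E-H^{(j+1)})>0$. By interlacing, $H^{(j+1)}$ has at most one eigenvalue in $[E,\infty)$, so it has none. This completes the induction.

Thus $\lambda_N<E$ with probability $1-o(1)$, and \eqref{tight} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}: Sufficient condition]
By a union bound, \eqref{crit} implies \eqref{small}, and we apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
An isotropic log-concave measure satisfies the Poincar\'e inequality with constant $O(\log n)$ \cite{Kl}. Applied to $x\mapsto x^TAx$, this gives \eqref{var} with $\Gamma=O(\log n)$. Each $h_{ab}$ is a polynomial of degree two in a log-concave vector, and $\E h_{ab}^2\le\Gamma/N$. The moments of such polynomials are comparable \cite{CW}, so $\E h_{ab}^6\lesssim(\Gamma/N)^3$.

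In case (2) we have $\Var(x_a^TAx_a)=2\sum_{i\ne j}A_{ij}^2$ and $h_{aa}=0$. Conditioning on $x_b$ gives $\E h_{ab}^6\le15N^{-3}$ for $a\ne b$.

In both cases \eqref{small} follows from Markov's inequality and a union bound.
\end{proof}

\section{Proof of Theorem \ref{thm:apriori}}\label{sec5}

The basic idea is as follows. By \eqref{rank1}, adding a vector changes $G$ by about $-G^2/(Nm)$ on average. Since $\partial_zG=G^2$, this change is cancelled by increasing $z$ by $1/(Nm)$. Before any vector is added, the Green function is a multiple of the identity, and the quadratic forms we need are the entries of $H$. We show that they change very little along the flow.

Fix $\tau\in[\nu,c_1]$, and write $\mu=\mu_\tau$ and $\Lambda=\sqrt{\delta_N}$. We work with $M\in\{N-1,N\}$ of the vectors, listed in a deterministic order as $\xi_1,\dots,\xi_M$. We work on the event that all entries $h_{ab}$ among them are at most $\delta_N$ in modulus. For large $N$ we have $\Gamma\le N^{\e/4}$.

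Let $G^{[j]}(z)$ be the Green function of $\gamma\sum_{i\le j}\xi_i\xi_i^T-\gamma^{-1}I$. Define
\[
z^{[0]}=\frac{\mu}{1-\gamma\mu},\qquad m^{[j]}=\frac1\gamma+\frac1N\tr G^{[j]}(z^{[j]}),\qquad z^{[j+1]}=z^{[j]}+\frac1{Nm^{[j]}} .
\]
The recursion is stopped if $z^{[j]}$ leaves the upper half-plane. For $a,b>j$, put
\[
Q^{[j]}_{ab}=\delta_{ab}/\gamma+\xi_a^TG^{[j]}(z^{[j]})\xi_b .
\]
Since $G^{[0]}(z^{[0]})=-\gamma(1-\gamma\mu)I$, we have
\be\label{initial}
m^{[0]}=\mu,\qquad Q^{[0]}_{ab}=\mu\delta_{ab}-(1-\gamma\mu)h_{ab},\qquad\im Q^{[0]}_{aa}=\nu(1+\gamma h_{aa}).
\ee
Let $\tau_j=\tau+1-j/N$. We call the step $j$ \emph{regular} if, for all $a,b>j$,
\be\label{regular}
|m^{[j]}-\mu|\le\frac{N^\e}{N\nu\tau_j},\qquad|Q^{[j]}_{ab}-\mu\delta_{ab}|\le\Lambda,\qquad\im Q^{[j]}_{aa}\le3\nu .
\ee

\begin{lem}\label{lem:flow}
With high probability on the event just described, all steps $0\le j\le M$ are regular.
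\end{lem}

\begin{proof}
The step $0$ is regular by \eqref{initial}. We show that, for each $j$, the event that the steps $0,\dots,j$ are regular while $j+1$ is not has probability at most $N^{-D}$. In what follows $i\le j$, and all estimates are made on the event that the steps $0,\dots,j$ are regular.

\smallskip
\emph{The trajectory.} Since $N\nu^3=N^{3\e}$ and $\tau_i\ge\nu$, we have $|m^{[i]}-\mu|\le N^{-2\e}\nu$. For $l\le j+1$, summing the first bound in \eqref{regular} gives
\be\label{traj}
\Big|z^{[l]}-\frac\mu{1-\gamma\mu}-\frac{l}{N\mu}\Big|\lesssim\frac{N^\e\log N}{N\nu}=o(\nu^2).
\ee
With \eqref{imzeta}, this shows that $\im z^{[l]}\asymp\nu\tau_l$.

Write $G=G^{[i]}(z^{[i]})$ and $\hat G=G^{[i]}(z^{[i+1]})$. Both depend only on $\xi_1,\dots,\xi_i$. Put $T_i=N\tau_i$. By \eqref{ward} and \eqref{regular}, for $a>i$,
\be\label{flowbounds}
\|\hat G\|\lesssim\frac1{\nu\tau_i},\qquad\|\hat G\|_{\HS}^2\lesssim\frac N{\tau_i},\qquad\|\hat G\xi_a\|^2\lesssim\frac1{\tau_i},
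\ee
and the same bounds hold for $G$. Replacing $G$ by $\hat G$ changes $m^{[i]}$ and $Q^{[i]}_{ab}$ by $O(1/T_i)$. We note that $1/T_i\le\nu^2N^{-3\e}$, and that $\sum_{i\le j}T_i^{-k}\lesssim T_j^{1-k}$ for $k>1$.

\smallskip
\emph{One step.} Let $B$ be a matrix independent of $\xi_1,\dots,\xi_{j+1}$, which we include in the initial $\sigma$-field. With $\xi=\xi_{i+1}$, put
\[
\hat m=\frac1\gamma+\frac{\tr\hat G}N,\qquad Q=\frac1\gamma+\xi^T\hat G\xi=\hat m+Z,\qquad W=\xi^T\hat GB\hat G\xi,\qquad\omega=\frac{\tr B\hat G^2}N .
\]
By \eqref{regular}, $|Q|\asymp|\hat m|\asymp1$, and $\im Q$ and $\im\hat m$ are $O(\nu)$. By \eqref{rank1} and the resolvent identity,
\[
\tr BG^{[i+1]}(z^{[i+1]})-\tr BG=\frac{\tr BG\hat G}{Nm^{[i]}}-\frac WQ=f_i-d_i-r_i,
\]
where
\[
f_i=\frac{\tr BG\hat G}{Nm^{[i]}}-\frac\omega{\hat m},\qquad
d_i=\frac{W-\omega}{\hat m}-\frac{\omega Z}{\hat m^2},\qquad
r_i=\frac WQ-\frac\omega{\hat m}-d_i=-\frac{(W-\omega)Z}{\hat mQ}+\frac{\omega Z^2}{\hat m^2Q}.
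\]
The $d_i$ are martingale differences, and
\[
|f_i|\lesssim N^{-2}|\tr BG\hat G^2|+|\omega|/T_i,\qquad|r_i|\le C\hat r_i,\qquad\hat r_i:=|W-\omega||Z|+|\omega||Z|^2 .
\]
We will apply Lemma \ref{lem:mart} to $d_i$ and $\min(|r_i|,C\hat r_i)$, or to $\im d_i$ and $\min(|\im r_i|,C\hat r_i)$. Write $\|\cdot\|_{(i)}$ for the $L^2$ norm with respect to $\xi_{i+1}$. By \eqref{quad},
\[
\|Z\|_{(i)}\lesssim\sqrt{\Gamma/T_i},\qquad\|W-\omega\|_{(i)}\le\sqrt\Gamma N^{-1}\|\hat GB\hat G\|_{\HS}.
\]
The quantity to be controlled in Lemma \ref{lem:mart} is
\[
\mathcal V=\Big(\sum_{i\le j}\|d_i\|_{(i)}^2\Big)^{1/2}+\sum_{i\le j}\big(\E_{i+1}\hat r_i+|f_i|\big).
\]

\smallskip
\emph{The trace.} Take $B=I/N$. By \eqref{flowbounds}, $|W|+|\omega|\lesssim1/T_i$, so $|d_i|+|r_i|\lesssim1/T_j$. Moreover,
\[
\|d_i\|_{(i)}\lesssim\sqrt\Gamma\,\nu^{-1}T_i^{-3/2},\qquad\E_{i+1}\hat r_i+|f_i|\lesssim\Gamma\nu^{-1}T_i^{-2}.
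\]
Hence $\mathcal V\lesssim\Gamma/(\nu T_j)$. Lemma \ref{lem:mart} with $b=N^{\e/2}/(\nu T_j)$ gives $|m^{[j+1]}-\mu|\lesssim b$. This proves the first bound in \eqref{regular} at step $j+1$.

\smallskip
\emph{The entries.} Take $B=\xi_{a'}\xi_a^T$ with $a,a'>j+1$. By \eqref{flowbounds},
\[
|\omega|\lesssim T_i^{-1},\qquad\|d_i\|_{(i)}\lesssim\sqrt\Gamma\,T_i^{-1},\qquad\E_{i+1}\hat r_i\lesssim\Gamma T_i^{-3/2},\qquad|f_i|\lesssim\nu^{-1}T_i^{-2}.
\]
Since $T_j\ge N\nu$, it follows that
\be\label{Vbound}
\mathcal V\lesssim\Gamma T_j^{-1/2}+(\nu T_j)^{-1}\lesssim N^{-\e}\nu .
\ee
Now $W=(\xi_a^T\hat G\xi_{i+1})(\xi_{i+1}^T\hat G\xi_{a'})$, and both factors are $O(\Lambda)$ by \eqref{regular}. Thus $|d_i|+|r_i|\lesssim\Lambda^2$. Lemma \ref{lem:mart} gives $|Q^{[j+1]}_{aa'}-Q^{[0]}_{aa'}|\lesssim\Lambda^2$. With \eqref{initial}, this proves the second bound in \eqref{regular}.

\smallskip
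\emph{The imaginary parts.} Take $a'=a$. The matrix $\im\hat G$ is nonnegative, so the Cauchy--Schwarz inequality gives $|\im\xi_a^T\hat G\xi_{i+1}|\lesssim\nu$. Hence $|\im W|\lesssim\Lambda\nu$. Using $|W|\lesssim\Lambda^2$ and the bounds on $\im Q$, $\im\hat m$ and $\omega$, we obtain $|\im d_i|+|\im r_i|\lesssim\Lambda\nu$. By \eqref{Vbound}, Lemma \ref{lem:mart} applies with $b=C\Lambda\nu$, and gives
\[
\im Q^{[j+1]}_{aa}\le2\nu+O(\Lambda\nu)\le3\nu .
\]
A union bound over $a,a'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
List the vectors so that $\xi_a$ is last. Then $G^{[N-1]}=G_a$, and $|z^{[N-1]}-z_\tau|=o(\nu\tau)$ by \eqref{traj}. By \eqref{ward}, moving the spectral parameter by less than half of its imaginary part changes $m_a$ and $Q_a$ by at most a constant times their imaginary parts. It therefore suffices to prove the estimates at the points $z^{[N-1]}$, for $\tau$ in a net of spacing $1/N$. Parts (1) and (2) follow from Lemma \ref{lem:flow}, with $M=N-1$ and $M=N$ respectively.

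For (3), we condition on $v=\xi_a$ and run the flow with the other $N-1$ vectors. Fix a deterministic $\theta$ with $\theta^2\ge1+\gamma^2\|v\|^2$, and restrict further to the event $\max_{b\ne a}|h_{ab}|\le\theta$. We add to \eqref{regular} the two conditions
\be\label{extra}
|v^TG^{[j]}(z^{[j]})\xi_b|\le C_1\theta\quad(j<b\le N-1),\qquad\im v^TG^{[j]}(z^{[j]})v\le\theta^2\nu\log N .
\ee
At $j=0$ the left sides are $|1-\gamma\mu||h_{ab}|$ and $\gamma^2\|v\|^2\nu$. For a suitable constant $C_1$, these are at most $C_1\theta/2$ and $\theta^2\nu$.

We repeat the induction. The second condition gives $\|\hat Gv\|^2\lesssim\theta^2\log N/\tau_i$, which we use in place of the last bound in \eqref{flowbounds}.

For $B=\xi_bv^T$ we get $\mathcal V\lesssim\theta\sqrt{\log N}\,N^{-\e}\nu$ and $|d_i|+|r_i|\lesssim\theta\Lambda$. The total change is $O(\theta\Lambda)$, so the first condition in \eqref{extra} propagates.

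For $B=vv^T$ we get $\mathcal V\lesssim\theta^2\log N\,N^{-\e}\nu$. We also have
\[
|v^T\hat G\xi_{i+1}|\lesssim\theta,\qquad|\im v^T\hat G\xi_{i+1}|\lesssim\theta\nu\sqrt{\log N},
\]
and hence $|\im d_i|+|\im r_i|\lesssim\theta^2\nu\sqrt{\log N}$. The total change of the imaginary part is $O(\theta^2\nu\sqrt{\log N})$, so the second condition propagates. The probability bounds are uniform in $v$ and $\theta$.

Finally, let $\theta_0^2=1+\gamma^2\|v\|^2=2+\gamma h_{aa}$. On $\Omega_a$ we have $|h_{ab}|\le2\theta_0/|\gamma|\le N^C\theta_0$. A union bound over the $O(\log N)$ values $\theta=2^k\theta_0$ in this range proves (3).
\end{proof}

\section{Proof of Theorem \ref{thm:gap} and Theorem \ref{thm:loop}}\label{sec6}

Both proofs start from \eqref{sce} and take the expectation over one vector. For this we must replace $\Xi$ by $\Xi_a$.

On $\Omega_a$ we have $\|x_b\|^2\le2n$ for $b\ne a$. By \eqref{var} and \eqref{fourth},
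\be\label{rowmoments}
\E_a\Big[h_{aa}^2+\sum_{b\ne a}h_{ab}^4\Big]\lesssim\frac\Gamma N,\qquad\text{hence}\qquad\p_a(\Omega^c)\le N^{-1+\e}\quad\text{on }\Omega_a .
\ee
Let $F$ be independent of $x_a$, and suppose that $|F|$ and $\|V\|_a$ are bounded by a power of $N$ on $\Xi_a$. Since $\p(\Omega\setminus\Xi)\le N^{-D}$ for every $D$, the Cauchy--Schwarz inequality gives
\be\label{cutoff}
\E\,\one_{\Xi_a\setminus\Xi}|FV|\le N^{-1/2+\e/2}\,\E\,\one_{\Xi_a}|F|\,\|V\|_a+N^{-D}.
\ee
With $V=1$, this also shows that $\E\one_{\Xi_a}|F|\le2\E\one_\Xi|F|+2N^{-D}$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $E\in[L+N^{-2/3+21\e},L+c_2]$, and choose $\tau\ge N^{-1/3+10\e}$ with $\re z_\tau=E$. Put
\[
\eta=N^{-\e}(\tau/N)^{1/2},\qquad z=E+i\eta,\qquad\varrho=\nu^2\tau/\eta=N^{-1/6+3\e}\tau^{1/2}.
\]
Then
\be\label{scales}
\nu\le\varrho\le N^{-2\e}\tau,\qquad\frac\eta\tau=\frac{N^{-2\e}}{N\eta},\qquad N\eta\tau\ge N^{14\e}.
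\ee
We move from $z_\tau$ to $z$ using \eqref{ward} and \eqref{normbounds}. On $\Xi_a$ this gives $|m_a-\mu_\tau|\lesssim\varrho$. On $\Xi$ it gives
\[
|Q_a-\mu_\tau|=o(1),\qquad\im Q_a\lesssim\varrho,\qquad|m-m_a|\lesssim|W_a|/N\lesssim\varrho/(N\eta).
\]
If $\mu=\mu_\tau+O(\varrho)$ and $\im\mu>0$, then by \eqref{imzeta},
\be\label{stab}
|P'(\mu)|\lesssim\tau,\qquad\tau\im\mu\lesssim\eta+|P(\mu)| .
\ee

Define $\Pi=N\eta P(m)/\tau$, $\Pi_a=N\eta P(m_a)/\tau$ and $U_a=|\Pi_a|+\varrho$. On $\Xi$ we have $|\Pi-\Pi_a|\lesssim\eta|W_a|\lesssim\varrho$.

Let $\Psi_a=N^{-1}\|G_a\|_{\HS}$. On $\Xi_a$, the relations \eqref{ward}, \eqref{scales} and \eqref{stab} give
\[
\Psi_a^2=\frac{\im m_a}{N\eta}\lesssim\frac{1+|\Pi_a|}{(N\eta)^2},\qquad\Psi_a^2\ge\frac{|\tr G_a|^2}{nN^2}=\frac{|1-\gamma m_a|^2}N\gtrsim\frac1N .
\]
By \eqref{quad},
\[
\|Z_a\|_a\le\sqrt\Gamma\,\Psi_a,\qquad\frac{\|W_a\|_a}N\le\Psi_a^2+\frac{\sqrt\Gamma\,\Psi_a}{N\eta}\lesssim\sqrt\Gamma\,\frac{1+|\Pi_a|}{(N\eta)^2}.
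\]

Fix an integer $p\ge2$. Let $Y=\Pi^{p-1}\bar\Pi^p$, and define $Y_a$ in the same way from $\Pi_a$. On $\Xi$,
\[
\Big(\frac1{Q_a}-\frac1m\Big)Y=-\frac{Z_aY_a}{m_a^2}+O\Big(\big(|Z_a|^2+|W_a|/N\big)U_a^{2p-1}+\eta|Z_a||W_a|U_a^{2p-2}\Big).
\]
The first term on the right has expectation zero on $\Xi_a$. By \eqref{cutoff} and $\Psi_a\gtrsim N^{-1/2}$, its expectation on $\Xi$ is $O(N^\e\E\one_{\Xi_a}\Psi_a^2U_a^{2p-1}+N^{-D})$. In the other terms we enlarge $\Xi$ to $\Xi_a$ and integrate over $x_a$. Then \eqref{sce} yields
\begin{align*}
\E\,\one_\Xi|\Pi|^{2p}&\lesssim\frac{N^\e}{N\eta\tau}\,\max_a\E\,\one_{\Xi_a}\big[(1+|\Pi_a|)U_a^{2p-1}+(1+|\Pi_a|)^{3/2}U_a^{2p-2}\big]+N^{-D}\\
&\lesssim N^{-13\e}\,\E\,\one_\Xi\big[(|\Pi|+\varrho)^{2p-2}+(|\Pi|+\varrho)^{2p}\big]+N^{-D}.
\end{align*}
By Young's inequality, $\E\one_\Xi|\Pi|^{2p}\lesssim N^{-4p\e}$. Since $p$ is arbitrary, $|\Pi|\le N^{-\e}$ with high probability on $\Omega$.

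By \eqref{stab} and \eqref{scales}, we then have $\im m\lesssim N^{-\e}/(N\eta)$. An eigenvalue in $[E-\eta,E+\eta]$ would give $\im m\ge1/(2N\eta)$. A union bound over a net of values of $E$ with spacing $1/N$ completes the proof.
\end{proof}

In the rest of the paper, all spectral parameters other than the $z_\tau$ have the form
\be\label{window}
z=L+\sigma N^{-2/3}w,\qquad|w|\le2N^{25\e},\qquad|\im w|\ge N^{-\e}/2 .
\ee
We apply \eqref{ward} and \eqref{normbounds} with $\tau=\nu$, and take complex conjugates if $\im z<0$. Together with \eqref{quad}, this gives on $\Xi_a$
\be\label{micro1}
\|G_a\|_{\HS}\prec N^{2/3},\qquad|m_a-\mu_*|\prec N^{-1/3},\qquad\|Z_a\|_a\prec N^{-1/3},\qquad\|W_a\|_a\prec N^{1/3}.
\ee
On $\Xi$ we obtain in addition
\be\label{micro2}
|Q_a-\mu_*|=o(1),\qquad\|G_a\xi_a\|^2\prec N^{1/3},\qquad\|G-G_a\|_{\HS}\prec N^{1/3},\qquad|m-m_a|\prec N^{-2/3}.
\ee
We fix $p$ and put $Y=\prod_{k=2}^ps(w_k)$. Let $Y_a$ be the same product with $m_a$ in place of $m$. Then $Y_a\prec1$ on $\Xi_a$, and $Y-Y_a\prec N^{-1/3}$ on $\Xi$.

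The assumption \eqref{var} controls only the second moment of $Z_a$. The next lemma shows that large values contribute little to this moment.

\begin{lem}\label{lem:UI}
We have $\E\,\one_\Xi|Z_a|^3\prec N^{-5/6}$ and $\E\,\one_{\Xi_a\setminus\Xi}|Z_a|^2\prec N^{-5/6}$.
\end{lem}

\begin{proof}
We may assume that $\im z>0$. Let $\tau_1=N^{-1/6}$ and $\Theta=|h_{aa}|+\max_{b\ne a}h_{ab}^2$. The exceptional event in Theorem \ref{thm:apriori}(3) is negligible here. Indeed, its conditional probability given $x_a$ is at most $N^{-D}$, while $|Z_a|\le N^C(1+\|x_a\|^2)$ and $\E\|x_a\|^4\le N^C$.

On the rest of $\Xi_a$ we have $|\partial_zZ_a(z_\tau)|\lesssim(1+\Theta)\log N/\tau$. We pass from $z$ to $z_\nu$ by \eqref{ward}, and then integrate along the curve $z_\tau$ up to $\tau_1$. This gives
\[
|Z_a(z)|\le N^{C\e}\tau_1+V,\qquad V=|Z_a(z_{\tau_1})|+N^{C\e}\tau_1\Theta .
\]
By \eqref{quad}, \eqref{normbounds} and \eqref{rowmoments}, we have $\|V\|_a^2\prec1/(N\tau_1)=N^{-5/6}$ on $\Xi_a$. Since $\p(\Xi_a\setminus\Xi)\prec N^{-1}$, the second claim follows.

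On $\Xi$ we have $|Z_a|\lesssim1$, and either $|Z_a|\le2N^{C\e}\tau_1$ or $|Z_a|\le2V$. Hence $|Z_a|^3\prec\tau_1|Z_a|^2+V^2$. The first claim now follows from \eqref{micro1}.
\end{proof}

We now turn to the second observation of the introduction. For one of the vectors $x=x_b$, define the fully symmetric tensor
\[
T_{ijkl}=\E\,x(i)x(j)x(k)x(l)-\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk},
\]
and put $\kappa_b(A,B)=\sum T_{ijkl}A_{ij}B_{kl}$. For complex symmetric $A$ and $B$,
\be\label{cov}
\E\,(x^TAx-\tr A)(x^TBx-\tr B)=2\tr AB+\kappa_b(A,B).
\ee
Since $\kappa_b$ depends only on the symmetric parts of its arguments, \eqref{var} implies that for all $A,B$,
\be\label{Tnorm}
|\kappa_b(A,B)|\le2\Gamma\|A\|_{\HS}\|B\|_{\HS}.
\ee
For two Green functions this bound is of order $N^{4/3}$, the same as $\tr G^2$. The following lemma improves it.

\begin{lem}\label{lem:kappa}
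For every $b$ and all $z,z'$ as in \eqref{window},
\[
\E\,\one_\Xi\,\kappa_b(G(z),G(z'))\,Y\prec N^{5/4}.
\]
\end{lem}

\begin{proof}
Write $\kappa=\kappa_b$, and use a prime for quantities evaluated at $z'$. Denote the expectation in the statement by $\mathcal A$. Put $y_a=G_a\xi_a$ and $y_a'=G_a'\xi_a$, and regard $T$ as a four-linear form on vectors. We insert \eqref{ident} in the first argument of $\kappa$ and \eqref{rank1} in the second. This gives
\be\label{three}
(1+\gamma z)\,\kappa(G,G')=-\gamma\kappa(I,G')+\gamma\sum_a\frac{\kappa(\xi_ay_a^T,G_a')}{Q_a}-\gamma\sum_a\frac{T(\xi_a,y_a,y_a',y_a')}{Q_aQ_a'} .
\ee
We multiply by $\one_\Xi Y$ and take expectations. The left side gives $(1+\gamma)^2\mathcal A+O_\prec(N^{2/3})$. Since $\|\gamma I\|_{\HS}=\sqrt N$, the first term on the right is $O_\prec(N^{7/6})$ by \eqref{Tnorm}.

\smallskip
\emph{The second term.} We have $\kappa(\xi_ay_a^T,G_a')=\xi_a^TBG_a\xi_a$, where $B_{ij}=\sum T_{ijkl}(G_a')_{kl}$. The matrix $B$ is independent of $x_a$, and $\|B\|_{\HS}\prec N^{2/3}$ on $\Xi_a$. Thus this quadratic form has conditional mean $N^{-1}\kappa(G_a,G_a')$, and by \eqref{quad} its norm $\|\cdot\|_a$ is $O_\prec(N^{1/3})$.

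On $\Xi$ we have $Y/Q_a-Y_a/\mu_*\prec|Z_a|+N^{-1/3}$. By the Cauchy--Schwarz inequality, \eqref{micro1} and \eqref{cutoff},
\[
\E\,\one_\Xi\frac{\kappa(\xi_ay_a^T,G_a')Y}{Q_a}=\frac1{N\mu_*}\E\,\one_{\Xi_a}\kappa(G_a,G_a')Y_a+O_\prec(1)=\frac{\mathcal A}{N\mu_*}+O_\prec(1).
\]
In the last step we used \eqref{micro2} and \eqref{Tnorm}. Hence the second term in \eqref{three} contributes $\gamma(1+\gamma)\mathcal A+O_\prec(N)$.

\smallskip
\emph{The third term.} We claim that
\be\label{claim}
\E\,\one_\Xi|\gamma\,T(\xi_a,y_a,y_a',y_a')|\prec N^{1/4}.
\ee
We decompose the spectrum of $K_a$ according to the distance to $L$. For $r=2^k\nu^2\le c_1^2$ with $k\ge0$, let $\mathcal P_r$ be the spectral projection on $r/2<|\lambda-L|\le r$, with no lower bound when $k=0$. Let $\mathcal P_1$ be the projection on the rest of the spectrum. These $O(\log N)$ projections do not depend on $x_a$.

Let $r<1$ and $\tau=\sqrt r$. For $\lambda$ in the block $r$ we have $|\lambda-z_\tau|\lesssim r\prec|\lambda-z|$, and the same with $z'$. For $\lambda$ in the last block we have $|\lambda-z_{c_1}|\lesssim|\lambda-z|$. Therefore \eqref{normbounds} implies
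\[
\operatorname{rank}\mathcal P_r\lesssim Nr^{3/2}\quad\text{on $\Xi_a$, for }r<1,\qquad\qquad
\|\mathcal P_ry_a\|+\|\mathcal P_ry_a'\|\prec r^{-1/4}\quad\text{on $\Xi$, for all }r.
\]
By the symmetry of $T$, it suffices to estimate $\gamma T(\xi_a,v_1,v_2,v_3)$, where $r_1\le r_2\le r_3$ and each $v_i$ is $\mathcal P_{r_i}y_a$ or $\mathcal P_{r_i}y_a'$. Put $\rho=\sqrt{r_1r_2}$. Since $r_3\ge\rho$, we have $\|v_1\|\|v_2\|\|v_3\|\prec\rho^{-3/4}$.

Suppose first that $\rho\ge N^{-1/3}$. We use \eqref{Tnorm} and $\|\gamma\xi_a\|^2=1+\gamma h_{aa}\le2$. The resulting bound is $\rho^{-3/4}\le N^{1/4}$.

Suppose next that $\rho<N^{-1/3}$. Then $r_2<1$, because $r_1\ge\nu^2$. Let $(u_\alpha)$ and $(u'_\beta)$ be real orthonormal bases of the ranges of $\mathcal P_{r_1}$ and $\mathcal P_{r_2}$, and let $(e_l)$ be the standard basis. Then $|T(\xi_a,v_1,v_2,v_3)|\le S\,\|v_1\|\|v_2\|\|v_3\|$, where
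\[
S^2=\sum_{\alpha,\beta,l}T(\xi_a,u_\alpha,u'_\beta,e_l)^2 .
\]
By isotropy and \eqref{Tnorm}, on $\Xi_a$,
\[
\E_aS^2=\frac1N\sum_{\alpha,\beta}\sum_{i,l}T(e_i,u_\alpha,u'_\beta,e_l)^2\le\frac{4\Gamma^2}N\operatorname{rank}\mathcal P_{r_1}\operatorname{rank}\mathcal P_{r_2}\prec N\rho^3 .
\]
The resulting bound is $N^{1/2}\rho^{3/4}\le N^{1/4}$. This proves \eqref{claim}.

\smallskip
Collecting the terms, we find
\[
(1+\gamma)^2\mathcal A=\gamma(1+\gamma)\mathcal A+O_\prec(N^{5/4}).
\]
The two coefficients differ by $1+\gamma\gtrsim1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
The function $\mathcal L$ is bounded by a power of $N$, so we may replace $\Omega$ by $\Xi$. Let $z_k=L+\sigma N^{-2/3}w_k$, where now $k\in\{1,\dots,p\}$. Quantities without an argument are evaluated at $z=z_1$. Let
\[
\partial_kY=\sigma N^{1/3}\prod_{l\ne1,k}s(w_l)
\]
be the derivative of $Y$ with respect to $m(z_k)$, and define $\partial_kY_a$ in the same way. All sums over $k$ run from $2$ to $p$.

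By \eqref{rank1}, \eqref{micro1} and \eqref{micro2}, we have on $\Xi$
\begin{align*}
\frac1{Q_a}-\frac1m&=-\frac{Z_a}{m_a^2}+\frac{Z_a^2-W_a/N}{\mu_*^3}+O_\prec\big(|Z_a|^3+N^{-1/3}|Z_a|^2+N^{-2/3}|Z_a|+N^{-1}\big),\\
Y-Y_a&=-\frac1{N\mu_*}\sum_k\partial_kY_a\,W_a(z_k)+O_\prec\Big(N^{-1/3}\sum_k|Z_a(z_k)|+N^{-2/3}\Big).
\end{align*}
We multiply these expansions, and bound the errors by \eqref{micro1} and Lemma \ref{lem:UI}. The result is
\[
\E\,\one_\Xi\Big(\frac1{Q_a}-\frac1m\Big)Y
=\E\,\one_\Xi\Big[-\frac{Z_aY_a}{m_a^2}+\frac{(Z_a^2-W_a/N)Y_a}{\mu_*^3}+\frac1{N\mu_*^3}\sum_k\partial_kY_a\,Z_aW_a(z_k)\Big]+O_\prec(N^{-5/6}).
\]

Next we replace $\Xi$ by $\Xi_a$ on the right. For the terms linear in $Z_a$ or $W_a$, the cost is $O_\prec(N^{-5/6})$ by \eqref{cutoff}. For $Z_a^2$ it is $O_\prec(N^{-5/6})$ by Lemma \ref{lem:UI}. For the last term, Lemma \ref{lem:UI} and the Cauchy--Schwarz inequality give the cost
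\[
O_\prec\big(N^{-1}\cdot N^{1/3}\cdot N^{-5/12}\cdot N^{1/3}\big)=O_\prec(N^{-3/4}).
\]
We can now integrate over $x_a$. By \eqref{cov},
\begin{align*}
\E_aZ_a&=0,\qquad\qquad\E_a[Z_a^2-W_a/N]=N^{-2}\big(\tr G_a^2+\kappa_a(G_a,G_a)\big),\\
\E_a[Z_aW_a(z_k)]&=N^{-2}\big(2\tr G_aG_a(z_k)^2+\kappa_a(G_a,G_a(z_k)^2)\big).
\end{align*}
By \eqref{micro2}, \eqref{Tnorm} and \eqref{cutoff}, we may return from $G_a,Y_a,\Xi_a$ to $G,Y,\Xi$ at a further cost $O_\prec(N^{-1})$.

By Lemma \ref{lem:kappa}, the term $\kappa_a(G,G)$ contributes $O_\prec(N^{-3/4})$. For the other cumulant terms we write $G(z_k)^2=\partial_{z'}G(z')|_{z'=z_k}$, and use Cauchy's formula on the circle of radius $|\im z_k|/2$. Lemma \ref{lem:kappa}, applied with the factor $s(w_k)$ omitted from $Y$, bounds their contribution by $O_\prec(N^{-3}N^{1/3}N^{2/3}N^{5/4})=O_\prec(N^{-3/4})$. Averaging over $a$ and using \eqref{sce}, we obtain
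\be\label{final}
\E\,\one_\Xi\,\mu_*^3P(m)Y=\E\,\one_\Xi\Big[\frac{\tr G^2}{N^2}\,Y+\frac2{N^3}\sum_k\partial_kY\,\tr GG(z_k)^2\Big]+O_\prec(N^{-3/4}).
\ee

It remains to rescale. We expand $\zeta$ at $\mu_*$, and use $\mu_*^4\sigma^3=1$ and \eqref{defs}. On $\Xi$,
\[
\mu_*^3P(m)=\mu_*^4(z-L)-(m-\mu_*)^2+O_\prec(N^{-1})=\frac{w_1-s(w_1)^2}{\sigma^2N^{2/3}}+O_\prec(N^{-1}).
\]
The resolvent identity gives
\[
\frac{\tr G^2}{N^2}=\frac{s'(w_1)}{\sigma^2N^{2/3}},\qquad
\frac{\partial_kY\,\tr GG(z_k)^2}{N^3}=\frac1{\sigma^2N^{2/3}}\,\partial_{w_k}\frac{s(w_1)-s(w_k)}{w_1-w_k}\prod_{l\ne1,k}s(w_l).
\]
Multiplying \eqref{final} by $\sigma^2N^{2/3}$, we conclude that $\E\one_\Xi\mathcal L(w_1,\dots,w_p)\prec N^{-1/12}$.
\end{proof}

\end{document}
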